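\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathcal E}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Hamiltonian stationary graphs with bounded Hessian]{Regularity and irregularity for the Hamiltonian stationary equation with bounded Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen and Warren proved that a weak solution of the variational Hamiltonian stationary equation is smooth if its Hessian is small. We determine the dimensions in which smallness can be dropped. For $n=2$, every $C^{1,1}$ weak solution is real analytic. For each $n\ge3$, there are $C^{1,1}$ weak solutions whose Lagrangian phase is nowhere continuous. In all dimensions, a $C^{1,1}$ weak solution whose phase has small mean oscillation has weakly harmonic phase. We also show that a Lipschitz gradient graph which is stationary under all ambient Hamiltonian variations is real analytic outside a closed set of dimension less than $n$, with no assumption on its phase.
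\end{abstract}
\maketitle

\section{Introduction}

This paper concerns Lipschitz Lagrangian graphs in $\mathbb C^n$ that are critical for volume under Hamiltonian variations. Chen and Warren \cite{CW} showed that $C^1$ Hamiltonian stationary submanifolds are real analytic. Their result rests on a regularity theorem for a fourth order equation, valid when the Hessian of the potential is below a dimensional constant. We show that this theorem holds for every bounded Hessian when $n=2$, and that it fails badly for large Hessians when $n\geq3$. We also give two conditions that restore regularity, up to a small singular set, in all dimensions.

We first fix the setting. Let $\Omega\subset\R^n$, $n\ge2$, be a domain and let $u\in C^{1,1}(\Omega)$. The gradient graph $\Gamma_u=\{(x,Du(x)):x\in\Omega\}$ is Lagrangian. Its induced metric and its phase are
\[
g=I+(D^2u)^2,\qquad \theta=\sum_{j=1}^n\arctan\lambda_j,
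\]
where the $\lambda_j$ are the eigenvalues of $D^2u$. At this level of regularity there are three notions of criticality. Following \cite{CW}, we call $u$ a weak solution of the \emph{variational Hamiltonian stationary equation} if
\begin{equation}\label{V}
\int_\Omega\sqrt{\det g}\,g^{ij}u_{ik}\eta_{jk}\,dx=0\qquad\text{for all }\eta\in C_c^\infty(\Omega).
\end{equation}
This is the Euler--Lagrange equation of the volume as a functional of $u$. We call the graph $\Gamma_u$ \emph{Hamiltonian stationary} if
\begin{equation}\label{HS}
\int_{\Gamma_u}\operatorname{div}_{\Gamma_u}(J\nabla f)\,d\mathcal H^n=0\qquad\text{for all }f\in C_c^\infty(\Omega\times\R^n).
\end{equation}
Finally, $u$ is a weak solution of the \emph{geometric Hamiltonian stationary equation} if $\theta\in W^{1,2}_{loc}(\Omega)$ and, in the weak sense,
\begin{equation}\label{G}
\Delta_g\theta=0.
\end{equation}
One has \eqref{G} $\Rightarrow$ \eqref{HS} $\Rightarrow$ \eqref{V}; see Section \ref{sEL}. In \eqref{V} and \eqref{HS} the phase is a priori only bounded and measurable.

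The geometric equation is now well understood. After the results of \cite{CW} under convexity conditions, its $C^{1,1}$ solutions were shown to be smooth for $n=2$ by Bhattacharya and Warren \cite{BW}, and for $n\le4$ by Bhattacharya \cite{Bh25}. Bhattacharya, Orriols and Skorobogatova \cite{BOS} proved that in general the singular set has dimension at most $n-5$, and that this is sharp. Ding \cite{Ding} developed a theory of Lagrangian currents with harmonic phase. All of these results assume that the phase has a square integrable gradient.

For the variational equation, the known results require smallness. By \cite[Theorem 1.1]{CW}, solutions with $\|u\|_{C^{1,1}}\le c(n)$ are smooth. A bound $\|D^2u\|\le 1-\delta$ on the operator norm suffices, since the volume integrand is then uniformly convex (see \cite{BS} and the discussion in \cite{Bh25}). So does small oscillation of the Hessian \cite{BCW,Bh22}. Whether such a requirement can be dropped was asked in \cite{Bh22}. Our first two theorems answer this in every dimension.

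\begin{thm}\label{T1}
Let $\Omega\subset\R^2$ and let $\Sigma\subset\Omega$ be a compact set of capacity zero, possibly empty. If $u\in C^{1,1}(\Omega)$ is a weak solution of \eqref{V} on $\Omega\setminus\Sigma$, then $u$ is real analytic and solves both \eqref{V} and \eqref{G} on $\Omega$.
\end{thm}

Here a compact set $\Sigma$ has capacity zero if there are $\phi_k\in C_c^\infty(\R^n;[0,1])$, equal to $1$ near $\Sigma$, with $\phi_k\to0$ in $W^{1,2}$.

\begin{thm}\label{T2}
Let $n\geq3$, let $\Omega\subset\R^n$ be a bounded domain, and let $0<\delta<\pi/2$. There is a weak solution $u\in C^{1,1}(\Omega)$ of \eqref{V} such that, almost everywhere,
\[
|\theta-\tfrac\pi2|<\delta\qquad\text{or}\qquad|\theta+\tfrac\pi2|<\delta,
\]
and each alternative holds on a set of positive measure in every ball of $\Omega$. If $n=3$, then $u$ can be chosen to agree with a quadratic polynomial to first order on $\partial\Omega$.
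\end{thm}

These solutions are not $C^2$ on any ball, and their phase is not in $W^{1,1}$ on any ball. In particular, \eqref{V} and \eqref{G} are different equations in $C^{1,1}$ exactly when $n\ge3$. The next theorem shows that oscillation of the phase is the only obstruction to their equivalence.

\begin{thm}\label{T3}
For every $n\ge2$ and $\Lambda>0$ there is $\omega=\omega(n,\Lambda)>0$ with the following property. Let $u$ be a weak solution of \eqref{V} with $\|D^2u\|\le\Lambda$, and suppose that
\begin{equation}\label{bmo}
\fint_B|\theta-\theta_B|\,dx\le\omega\qquad\text{for every ball }B\subset\Omega,
\end{equation}
where $\theta_B$ is the mean of $\theta$ on $B$. Then $u$ is a weak solution of \eqref{G}. Consequently $u$ is real analytic outside a relatively closed set of Hausdorff dimension at most $n-5$, which is empty if $n\le4$.
\end{thm}

The last sentence follows from the preceding one by \cite{BOS}, and the example there shows that $n-5$ is sharp. Theorem \ref{T3} is local. Together with the De Giorgi--Nash theorem, it shows that a $C^{1,1}$ solution of \eqref{V} solves \eqref{G} if and only if its phase is continuous.

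For the geometric problem \eqref{HS}, we obtain partial regularity with no condition on the phase or on the size of the Lipschitz constant.

\begin{thm}\label{T4}
Suppose that $\|D^2u\|\le\Lambda$ and that $\Gamma_u$ is Hamiltonian stationary. Then $u$ is real analytic outside a relatively closed set of Hausdorff dimension at most $n-\delta$, where $\delta=\delta(n,\Lambda)>0$.
\end{thm}

Thus the graphs in Theorem \ref{T2} are not Hamiltonian stationary over any open set. When $n=2$, the singular set in Theorem \ref{T4} is empty by Theorem \ref{T1}. We do not know whether \eqref{HS} implies \eqref{G} when $n\ge3$, and we do not determine the best constant $c(n)$ for $n\geq3$.

Theorems \ref{T1} and \ref{T2} may be compared with the Lawson--Osserman conjecture, which asserts that Lipschitz graphs critical for area under vertical variations are stationary. Hirsch, Mooney and Tione \cite{HMT} proved it for two-dimensional graphs. Their theorem does not apply to \eqref{V}, where only gradient fields are allowed as variations.

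The proofs go as follows. Subtracting the special Lagrangian calibration of phase $t$ from the volume turns \eqref{V} into a linear double divergence equation for $\theta-t$. In the plane this equation is uniformly elliptic for a range of $t$. A De Giorgi iteration across these equations gives continuity of $\theta$, and Theorem \ref{T1} then follows from Theorem \ref{T3}. The linear theory behind this step is that of adjoint solutions \cite{Bau,FS,Jaa}. For Theorem \ref{T2}, we note that the volume integrand is close to $|\det D^2u|$ for large Hessians. For that integrand we exhibit a nondegenerate cycle of six matrices, analogous to the $T_N$ configurations of M\"uller--\v Sver\'ak \cite{MS} and Sz\'ekelyhidi \cite{Sz}. We then apply convex integration in its Baire category form \cite{Kir}. For Theorem \ref{T4}, a suitable Hamiltonian yields a Caccioppoli inequality relative to every graphical Lagrangian plane. After that we follow the methods of Evans \cite{Ev86} and Kristensen--Mingione \cite{KM} for quasiconvex minimizers. Theorem \ref{T3} follows by comparison with special Lagrangian graphs.

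Section \ref{sEL} compares the three equations. Section \ref{s2D} proves Theorem \ref{T1}. The cycle is built in Section \ref{scycle} and is used in Section \ref{swild} to prove Theorem \ref{T2}. Section \ref{sexcess} contains the excess estimates and the proof of Theorem \ref{T4}. Theorem \ref{T3} is proved in Section \ref{sphase}, independently of Sections \ref{s2D}--\ref{swild}.

\section{The Euler--Lagrange equations}\label{sEL}

Let $\Sym(n)$ be the space of symmetric matrices, with inner product $M:N=\tr(MN)$, associated norm $|M|$, and operator norm $\|M\|$. For $M\in\Sym(n)$ put
\[
F(M)=\sqrt{\det(I+M^2)},\quad A(M)=F(M)(I+M^2)^{-1},\quad S(M)=A(M)M.
\]
Then $S=DF$, and \eqref{V} says that $\int S(D^2u):D^2\eta=0$. We omit the argument when it is $D^2u$. All equations are invariant under the rescaling $u\mapsto r^{-2}u(x_0+r\,\cdot)$.

Since $\det(I+\ii M)=Fe^{\ii\theta}$, we have
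\begin{equation}\label{cof}
\cof(I+\ii M)=e^{\ii\theta}(A-\ii S).
\end{equation}
For $M=D^2u$ with $u\in C^{1,1}$, the rows of this matrix are divergence free, by the Piola identity. Also
\[
F(M+s\,a\otimes a)=F(M)\,\big|1+\ii s\,a\cdot(I+\ii M)^{-1}a\big|.
\]
Differentiating twice in $s$ gives
\begin{equation}\label{LH}
D^2F(M)[a\otimes a,a\otimes a]=F(M)\big(a\cdot(I+M^2)^{-1}a\big)^2>0\qquad(a\ne0).
\end{equation}

For a Lipschitz vector field $(Y'(x),Y''(x))$ along $\Gamma_u$, the tangential divergence multiplied by $F$ is $A:DY'+S:DY''$. As $J\nabla f=(-f_y,f_x)$, the left side of \eqref{HS} equals
\begin{equation}\label{fv}
\delta V(f)=\int_\Omega S:D\big[f_x(x,Du)\big]-A:D\big[f_y(x,Du)\big]\,dx.
\end{equation}
Since $Du$ is locally bounded, $f$ only needs to have compact support in $x$. The choice $f=\eta(x)$ shows that \eqref{HS} implies \eqref{V}.

\begin{prop}\label{equiv}
If $u\in C^{1,1}$ and $\theta\in W^{1,2}_{loc}$, then \eqref{V}, \eqref{HS} and \eqref{G} are equivalent.
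\end{prop}

\begin{proof}
Let $Y$ be a compactly supported Lipschitz field. Pairing the divergence free matrix \eqref{cof} with $D(e^{-\ii\theta}Y)$ gives
\[
\int(A-\ii S):DY=\ii\int(A-\ii S)D\theta\cdot Y .
\]
Thus $\int A:DY=\int SD\theta\cdot Y$ and $\int S:DY=-\int AD\theta\cdot Y$. Substituting in \eqref{fv},
\[
\delta V(f)=-\int AD\theta\cdot D\big[f(x,Du)\big]\,dx .
\]
Since $A=\sqrt{\det g}\,g^{-1}$, this vanishes for all $f$ if \eqref{G} holds. Its vanishing for all $f=\eta(x)$ is \eqref{G}.
\end{proof}

When $\theta$ is merely bounded, we can still subtract a calibration. Write $\theta_j=\arctan\lambda_j$.

\begin{prop}\label{adjoint}
Let $u\in C^{1,1}$ solve \eqref{V}, let $t\in\R$, and put $\varphi=\theta-t$. Then, in distributions,
\[
\partial_{jk}\big(b_t^{jk}\,(\theta-t)\big)=0,\qquad b_t=\frac{\sin(\varphi/2)}{\varphi/2}\Big(\cos\frac\varphi2\,A+\sin\frac\varphi2\,S\Big).
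\]
The eigenvalues of $b_t$ are $\frac{\sin(\varphi/2)}{\varphi/2}\,F\cos\theta_j\cos(\frac\varphi2-\theta_j)$, for $j=1,\dots,n$.
\end{prop}

\begin{proof}
By \eqref{cof},
\[
S+\operatorname{Im}\big(e^{-\ii t}\cof(I+\ii D^2u)\big)=\sin\varphi\,A+(1-\cos\varphi)S=\varphi\, b_t.
\]
Both terms on the left have zero double divergence. The matrices $A$ and $S$ are simultaneously diagonalizable, with eigenvalues $F\cos^2\theta_j$ and $F\cos\theta_j\sin\theta_j$.
\end{proof}

The following removability statement is a case of Serrin's theorem \cite{Ser}.

\begin{lem}\label{remove}
Let $u\in C^{1,1}(\Omega)$ solve \eqref{G} on $\Omega\setminus\Sigma$, where $\Sigma$ is relatively closed and its compact subsets have capacity zero. Then $u$ solves \eqref{G} on $\Omega$.
\end{lem}

\begin{proof}
Let $\zeta\in C_c^\infty(\Omega)$. Put $\zeta_k=(1-\phi_k)\zeta$, with $\phi_k$ as in the definition of capacity zero for $\Sigma\cap\operatorname{supp}\zeta$. Then $\zeta_k\to\zeta$ in $W^{1,2}$. Testing with $\theta\zeta_k^2$ gives $\int\zeta_k^2|D\theta|^2\le C\int|D\zeta_k|^2$. So $\zeta_k\theta$ is bounded in $W^{1,2}$, and $\zeta\theta\in W^{1,2}$. As $\zeta$ is arbitrary, $\theta\in W^{1,2}_{loc}(\Omega)$. Now test with $\zeta_k$ and let $k\to\infty$.
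\end{proof}

Let $\Sing u$ be the complement in $\Omega$ of the largest open set on which $u$ is smooth. We will use the following result. Its dimension bound for constant phase appears earlier in \cite[Theorem 3.9]{Dim}.

\begin{thm}[{\cite[Theorem 1.1]{BOS}}]\label{BOS}
If $u\in C^{1,1}$ is a weak solution of \eqref{G}, then $\Sing u$ is empty for $n\le4$ and has Hausdorff dimension at most $n-5$ for $n\ge5$.
\end{thm}

\section{Proof of Theorem \ref{T1}}\label{s2D}

In this section $n=2$. Let $b$ be a measurable symmetric matrix field on $B_1$ with $\lambda I\le b\le\lambda^{-1}I$. Put $L=b^{jk}\partial_{jk}$ and $W=W^{2,2}(B_1)\cap W_0^{1,2}(B_1)$. Recall that $W$ embeds in $C(\overline B_1)$ and in $W^{1,q}$ for all $q<\infty$. We use two classical facts.

\begin{enumerate}
\item[(a)] The map $L:W\to L^2(B_1)$ is an isomorphism, and $\|\psi\|_{W^{2,2}}\le C(\lambda)\|L\psi\|_{L^2}$ \cite{Tal}. If $\psi\in W$ and $L\psi\le0$, then $\psi\ge0$ \cite[Theorem 9.1]{GT}.
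\item[(b)] If $Z\subset B_{1/2}$ has measure at least $\frac12|B_{1/2}|$, and $\psi\in W$ solves $L\psi=-1_Z$, then $\psi\ge c(\lambda)>0$ on $B_{1/2}$ \cite{Ev85,FS}.
\end{enumerate}
The lower bound (b) extends from smooth to measurable coefficients by approximation, using (a).

\begin{lem}\label{kato}
Let $w\in L^\infty(B_1)$ satisfy $\int wL\eta=0$ for all $\eta\in C_c^\infty(B_1)$. There is a nonnegative Radon measure $\mu$ on $B_1$ such that, for both $v=w_+$ and $v=w_-$,
\begin{equation}\label{mu}
\int vL\eta\,dx=\int\eta\,d\mu
\end{equation}
for all compactly supported $\eta\in W^{2,2}(B_1)$. Moreover, with $C=C(\lambda)$ and $0<r<R\le1$:
\begin{enumerate}
\item[(i)] $\|v\|_{L^2(B_r)}\le C(R-r)^{-2}\|v\|_{L^{3/2}(B_R)}$;
\item[(ii)] if $v$ vanishes on at least half of $B_{1/2}$, then $\int_{B_{1/2}}v\le C\mu(B_1)$;
\item[(iii)] if $v=0$ a.e. in $B_R\setminus B_r$, then $v=0$ a.e. in $B_R$.
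\end{enumerate}
\end{lem}

\begin{proof}
Choose smooth $b_k\to b$ a.e., with the same ellipticity bounds, and let $L_k$ be the corresponding operators. By (a), there is $w_k\in L^2$ with $\int w_kL_k\psi=\int wL\psi$ for all $\psi\in W$. Then
\[
\int(w_k-w)L_k\psi=\int w\,(b-b_k):D^2\psi\le C\|w(b-b_k)\|_{L^2}\|L_k\psi\|_{L^2},
\]
so $w_k\to w$ in $L^2$. Also $L_k^*w_k=0$ in $B_1$, so $w_k$ is smooth there. For $\Phi(s)=\sqrt{s^2+\tau^2}$,
\[
L_k^*\Phi(w_k)=\Phi''(w_k)\,Dw_k\cdot b_kDw_k+\big(\partial_{jl}b_k^{jl}\big)\big(\Phi(w_k)-w_k\Phi'(w_k)\big).
\]
The first term is nonnegative, and $0\le\Phi-s\Phi'\le\tau$. Letting $\tau\to0$ and then $k\to\infty$ gives $\int|w|L\eta\ge0$ for smooth compactly supported $\eta\ge0$. Since $w_\pm=(|w|\pm w)/2$, we obtain \eqref{mu} for smooth $\eta$. The general case follows by mollification.

(i) Let $\psi\in W$ solve $L\psi=-v1_{B_r}$. Then $\psi\ge0$ and $\|\psi\|_{W^{1,3}}\le C\|v\|_{L^2(B_r)}$. Let $\zeta\ge0$ be a standard cutoff supported in $B_R$ and equal to $1$ on $B_r$. Taking $\eta=\zeta\psi$ in \eqref{mu} gives
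\[
\int_{B_r}v^2\le\int v\,(2D\zeta\cdot bD\psi+\psi L\zeta)\le\frac{C}{(R-r)^2}\|v\|_{L^{3/2}(B_R)}\|v\|_{L^2(B_r)}.
\]

(ii) Let $Z=B_{1/2}\cap\{v=0\}$. Let $\psi_0,\psi_1\in W$ solve $L\psi_0=-1_Z$ and $L\psi_1=-1$. By (a) and (b), there is $\kappa=\kappa(\lambda)>0$ such that $\psi=\psi_0-\kappa\psi_1-\kappa$ is at least $\kappa$ on $B_{1/2}$. We have $L\psi=\kappa-1_Z$, and $\psi=-\kappa$ on $\partial B_1$. Choose a smooth convex $\Phi$ with $\Phi=0$ on $(-\infty,0]$ and $\Phi'=1$ on $[\kappa,\infty)$. Then $\Phi(\psi)\in W^{2,2}$ has compact support, and
\[
C\mu(B_1)\ge\int vL\Phi(\psi)\ge\int v\,\Phi'(\psi)(\kappa-1_Z)\ge\kappa\int_{B_{1/2}}v .
\]

(iii) With $\zeta$ as in (i), take $\eta=\zeta\,(2-|x|^2)$. This gives $0\le-2\int_{B_r}v\tr b$.
\end{proof}

\begin{prop}\label{cont}
If $n=2$ and $u\in C^{1,1}(\Omega)$ solves \eqref{V}, then the essential oscillation of $\theta$ on $B_r(x_0)$ tends to zero as $r\to0$, for every $x_0\in\Omega$.
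\end{prop}

\begin{proof}
Suppose $\|D^2u\|\le\Lambda$, and put $\gamma=\frac\pi2-\arctan\Lambda$. Then
\[
|\theta|+|\theta_1-\theta_2|=2\max_j|\theta_j|\le\pi-2\gamma .
\]
At a point where $|t|\le|\theta|+\gamma$, the quantity $\varphi=\theta-t$ therefore satisfies
\[
\Big|\frac\varphi2-\theta_j\Big|\le\frac{|\theta_1-\theta_2|+|t|}2\le\frac\pi2-\frac\gamma2,\qquad\Big|\frac\varphi2\Big|\le\pi-\frac{3\gamma}2 .
\]
So the matrix $b_t$ of Proposition \ref{adjoint} satisfies $\lambda I\le b_t\le\lambda^{-1}I$ at that point, with $\lambda=\lambda(\Lambda)>0$.

Take $x_0=0$ and let $\ell=\lim_{r\to0}\operatorname{ess\,inf}_{B_r}|\theta|$. After rescaling, $|\theta|\ge\ell-\gamma/2$ a.e. in $B_1\subset\Omega$. Let
\[
\mathcal I=[-\ell-\gamma/2,\ \ell+\gamma/2].
\]
For every $t\in\mathcal I$, Lemma \ref{kato} applies to $w=\theta-t$ and $b=b_t$. Call the resulting measure $\mu_t$. Because $n=2$, rescaling a disc to unit size does not change the mass that $\mu_t$ gives to it. Let $\hat\theta$ be the truncation of $\theta$ to $\mathcal I$, and fix $h>0$.

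\emph{Claim.} There is $\sigma>0$ with the following property. If $B_s(y)\subset B_1$ and $\mu_t(B_s(y))\le\sigma$ for all $t\in\mathcal I\cap h\mathbb Z$, then the essential oscillation of $\hat\theta$ on $B_{s/4}(y)$ is at most $4h$.

To prove this, rescale $B_s(y)$ to $B_1$ and let $m$ be a median of $\hat\theta$ on $B_{1/2}$. We show that $\hat\theta\le m+2h$ on $B_{1/4}$. The bound $\hat\theta\geq m-2h$ is symmetric. Let $t$ be the least element of $h\mathbb Z$ with $t\ge m$. We may assume $t+h<\max\mathcal I$, since otherwise there is nothing to prove. Then $(\theta-t)_+$ vanishes on at least half of $B_{1/2}$, so its integral over $B_{1/2}$ is at most $C\sigma$ by (ii). Put
\[
t_k=t+h(1-2^{-k}),\qquad r_k=\tfrac14+2^{-k-2},\qquad Y_k=\int_{B_{r_k}}(\theta-t_k)_+^{3/2}.
\]
All $t_k$ lie in $\mathcal I$. By H\"older's inequality, (i) at the level $t_{k+1}$, and Chebyshev's inequality,
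\begin{align*}
Y_{k+1}&\le\|(\theta-t_{k+1})_+\|_{L^2(B_{r_{k+1}})}^{3/2}\,\big|B_{r_{k+1}}\cap\{\theta>t_{k+1}\}\big|^{1/4}\\
&\le C(\Lambda,h)\,16^k\,Y_k^{5/4}.
\end{align*}
Since $\theta$ is bounded, $Y_0\le C\sigma$. If $\sigma$ is small, then $Y_k\to0$, and so $\theta\le t+h$ on $B_{1/4}$. The claim follows.

Each $\mu_t$ is locally finite. Hence, for all small $r$, we have $\mu_t(B_{2r}\setminus\{0\})\le\sigma$ for the finitely many $t\in\mathcal I\cap h\mathbb Z$. Apply the claim to the discs $B_{r/2}(y)$, for $64$ equally spaced points $y\in\partial B_r$. Consecutive discs $B_{r/8}(y)$ overlap, and together they cover an annulus around $\partial B_r$. On this annulus, $\hat\theta$ thus takes its values in an interval $[\alpha,\beta]\subset\mathcal I$ of length at most $256h$.

If $\beta<\max\mathcal I$, then $(\theta-\beta)_+$ vanishes on the annulus, and hence on $B_r$ by (iii). So in every case $\hat\theta\le\beta$ on $B_r$. Similarly $\hat\theta\ge\alpha$ on $B_r$. As $h$ was arbitrary, $\hat\theta$ has an essential limit $c$ at the origin. From $|\hat\theta|=\min(|\theta|,\ell+\gamma/2)$ we get $|c|=\ell$. Thus $c$ is an interior point of $\mathcal I$, and $\theta=\hat\theta$ a.e. near the origin.
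\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Proposition \ref{cont}, condition \eqref{bmo} holds on a small disc around each point of $\Omega\setminus\Sigma$. By Theorem \ref{T3}, $u$ solves \eqref{G} on $\Omega\setminus\Sigma$. By Lemma \ref{remove} and Proposition \ref{equiv}, it solves \eqref{G} and \eqref{V} on $\Omega$. The same argument, now with $\Sigma=\emptyset$, shows that $u$ is real analytic on $\Omega$.
\end{proof}

\section{A cycle of six matrices}\label{scycle}

In this section $n=3$. Put
\[
S_\eps(M)=\sqrt{\det(\eps^2I+M^2)}\,(\eps^2I+M^2)^{-1}M .
\]
For $\eps>0$ this equals $\eps^2S(M/\eps)$. So if $S_\eps(D^2u)$ has zero double divergence, then $u/\eps$ solves \eqref{V}. For invertible $M$, the expression is smooth in $(\eps,M)$ up to $\eps=0$, and
\[
S_0(M)=\operatorname{sgn}(\det M)\cof M .
\]

A \emph{state} is a pair $z=(P,Q)\in\Sym(3)^2$. One should think of $P$ as a Hessian and of $Q$ as a field with zero double divergence. Plane waves compatible with these constraints have their amplitudes in the cone
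\[
\mathcal W=\{(s\,a\otimes a,Z)\in\Sym(3)^2:\ s\in\R,\ a\in\R^3\setminus\{0\},\ a\cdot Za=0\}.
\]
We say that there is a \emph{step} from $z$ to $z'$, with \emph{tip} $X\in\Sym(3)$ and \emph{ratio} $\rho>1$, if
\begin{equation}\label{step}
z=\frac1\rho\,z'+\Big(1-\frac1\rho\Big)(X,S_\eps(X))\qquad\text{and}\qquad z-(X,S_\eps(X))\in\mathcal W .
\end{equation}

\begin{prop}\label{cycle}
There are a state $z_*=(P_*,Q_*)$ and invertible matrices $X_1^*,\dots,X_6^*$ with the following properties.
\begin{enumerate}
\item The matrices $X_1^*,X_2^*,X_3^*$ have exactly two negative eigenvalues, and $X_4^*,X_5^*,X_6^*$ have exactly one.
\item Let $\mathcal V_i$ be neighborhoods of $X_i^*$. There are $\eps_*>0$ and an open ball $\mathcal O$ centered at $z_*$ such that, for $0\le\eps<\eps_*$, every $z\in\mathcal O$ is joined to $z_*$ by six successive steps, the $i$-th tip lying in $\mathcal V_i$.
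\end{enumerate}
\end{prop}

\begin{proof}
Let $s_i=1$ for $i\le3$ and $s_i=-1$ for $i\ge4$. Given an initial state $(P_0,Q_0)$ and parameters $a_i\in\R^3\setminus\{0\}$, $\rho_i>1$, define for $1\le i\le6$
\begin{gather*}
P_i=P_{i-1}+s_i\,a_i\otimes a_i,\qquad X_i=P_{i-1}-\frac{s_i}{\rho_i-1}\,a_i\otimes a_i,\\
Q_i=\rho_iQ_{i-1}-(\rho_i-1)S_\eps(X_i).
\end{gather*}
These formulas give six steps ending at $z_*$, provided that
\begin{equation}\label{system}
a_i\cdot\big(Q_{i-1}-S_\eps(X_i)\big)a_i=0\quad(1\le i\le6),\qquad(P_6,Q_6)=z_* .
\end{equation}
We will solve \eqref{system} for $\eps=0$ and $(P_0,Q_0)=z_*$. We will then show that its linearization in the parameters $(a_i,\rho_i)$ is surjective at that solution. Assertion (2) then follows from the implicit function theorem.

\emph{Step 1: the data.} Let $m=\sqrt{11}/2$ and
\[
H=\begin{pmatrix}\frac12&m&0\\ m&-\frac12&0\\0&0&0\end{pmatrix},\qquad E=H^2-2I=\operatorname{diag}(1,1,-2).
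\]
The eigenvalues of $H$ are $\pm\sqrt3$ and $0$, so
\begin{equation}\label{cofH}
\cof(H+\tau I)=H^2-\tau H+(\tau^2-3)I .
\end{equation}
Put $V=(E-2H)/4$ and $V'=(E+2H)/4$. These matrices are traceless, and
\[
4V=\begin{pmatrix}0&-2m&0\\-2m&2&0\\0&0&-2\end{pmatrix},\qquad
\begin{aligned}\cof(H-I)&=V+3V',\\ \cof(H+I)&=V'+3V.\end{aligned}
\]
We set $P_*=H-I$ and $Q_*=\cof P_*-2V=3V'-V$. Let $R(x_1,x_2,x_3)=(-x_2,x_1,x_3)$, so that $RHR^T=-H$ and $RVR^T=V'$. The base values of the parameters are
\begin{gather*}
a_1=(0,1,1),\quad a_2=(\sqrt2,0,0),\quad a_3=(0,1,-1),\quad a_{3+i}=Ra_i,\\
(\rho_1,\rho_2,\rho_3)=(\rho_4,\rho_5,\rho_6)=(2,\tfrac54,\tfrac65).
\end{gather*}
For these values, $\sum_{i\le3}a_i\otimes a_i=\sum_{i\ge4}a_i\otimes a_i=2I$. Hence $P_3=H+I$ and $P_6=P_*$. Moreover $a_i\cdot Va_i=0$ for $i\le3$, and $a_i\cdot V'a_i=0$ for $i\geq4$.

The determinants of $P_0,P_1,P_2,P_3$ are $2,\frac12,-\frac32,-2$. The determinant is affine along rank one lines, so
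\[
\det X_i=\frac{\rho_i\det P_{i-1}-\det P_i}{\rho_i-1}=\frac72,\ \frac{17}2,\ 1\qquad\text{for }i=1,2,3 .
\]
For $i\le3$ we have $X_i\le H+I$, so $X_i$ has a negative eigenvalue. As $\det X_i>0$, it has exactly two. Finally $X_{3+i}=-RX_iR^T$. Taking $X_i^*$ to be these matrices gives (1).

\emph{Step 2: reduction of the system.} Keep $\eps=0$ and $(P_0,Q_0)=z_*$, and let the parameters vary near their base values. Then $S_0(X_i)=s_i\cof X_i$. The cofactor matrix is affine along rank one lines, and $a\cdot\cof(P+s\,a\otimes a)\,a$ does not depend on $s$. Therefore
\begin{gather*}
Q_i-s_i\cof P_i=\rho_i\,(Q_{i-1}-s_i\cof P_{i-1}),\\
a_i\cdot(Q_{i-1}-S_0(X_i))a_i=a_i\cdot(Q_{i-1}-s_i\cof P_{i-1})a_i .
\end{gather*}
Put $\alpha=\rho_1\rho_2\rho_3$, $\beta=\rho_4\rho_5\rho_6$ and $Y=\cof P_3-\alpha V$. Starting from $Q_0-\cof P_0=-2V$, we find
\[
Q_3+\cof P_3=2Y,\qquad Q_6+\cof P_6=2\beta Y .
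\]
Define $\gamma_i=a_i\cdot Va_i$ for $i\le3$ and $\gamma_i=a_i\cdot Ya_i$ for $i\ge4$. Up to nonvanishing factors and a change of coordinates in the target, \eqref{system} becomes
\begin{equation}\label{reduced}
\gamma_1=\dots=\gamma_6=0,\qquad P_6=P_*,\qquad\beta Y=3V'.
\end{equation}
At the base values, $\alpha=\beta=3$ and $Y=V'$. So \eqref{reduced} holds there.

\emph{Step 3: surjectivity.} Dots denote variations at the base values. First, the map $(a_1,a_2,a_3)\mapsto(P_3,\gamma_1,\gamma_2)$ is a submersion. Indeed, write $\dot a_i=\sum_{j\le3}c_{ij}a_j$. Then $\dot P_3=\sum_{i,j}(c_{ij}+c_{ji})a_i\otimes a_j$ is arbitrary. If $c$ is antisymmetric with $c_{12}=0$, then $\dot P_3=0$ and
\[
\dot\gamma_1=2c_{13}\,a_1\cdot Va_3=2c_{13},\qquad\dot\gamma_2=2c_{23}\,a_2\cdot Va_3=-\sqrt2\,m\,c_{23}.
\]
By symmetry, when the other parameters are fixed, $(a_4,a_5,a_6)\mapsto(P_6,\gamma_4,\gamma_5)$ is a submersion. The matrices $P_i$ do not depend on the ratios. Varying in turn $(a_1,a_2,a_3)$, $\rho_1$, $(a_4,a_5,a_6)$ and $\rho_4$, we see that the map from the parameters to
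\[
(P_3,P_6,\alpha,\beta,\gamma_1,\gamma_2,\gamma_4,\gamma_5)
\]
is a submersion.

Next, $\gamma_1+\gamma_2+\gamma_3=V:(P_3-P_*)$ and $\gamma_4+\gamma_5+\gamma_6=Y:(P_3-P_6)$. It therefore suffices to show that the map
\[
(P_3,P_6,\alpha,\beta)\longmapsto\big(V:(P_3-P_*),\ Y:(P_3-P_6),\ P_6,\ \beta Y\big),
\]
between spaces of dimension $14$, has injective differential. On its kernel,
\[
V:\dot P_3=0,\qquad2\tr\dot Y+V':\dot P_3=0,\qquad\dot P_6=0,\qquad3\dot Y=-\dot\beta V',
\]
where $\dot Y=D\cof(P_3)[\dot P_3]-\dot\alpha V$. Since $\tr V'=0$, it follows that $\dot P_3$ is orthogonal to $\mathcal T=\operatorname{span}(V,V')$, and that $D\cof(P_3)[\dot P_3]\in\mathcal T$.

In an orthonormal eigenbasis of $H$, the space $\mathcal T$ consists of all traceless diagonal matrices, and $P_3=\operatorname{diag}(p_1,p_2,p_3)$ is invertible. For distinct $j,k,l$, the $(j,k)$ entry of $D\cof(P_3)[\dot P_3]$ is $-p_l(\dot P_3)_{jk}$. So $\dot P_3$ is diagonal. Being orthogonal to $\mathcal T$, it equals $\tau I$ for some $\tau$. By \eqref{cofH}, $D\cof(P_3)[I]=2I-H$, which has nonzero trace. Thus $\tau=0$. Then $3\dot\alpha V=\dot\beta V'$, which forces $\dot\alpha=\dot\beta=0$.
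\end{proof}

\section{Proof of Theorem \ref{T2}}\label{swild}

If $n>3$, take a three-dimensional solution on a large ball and regard it as a function independent of $x_4,\dots,x_n$. This leaves the phase unchanged and adds only zero entries to $S$. So we assume $n=3$.

Let $\mathcal V_i$ be an open ball around $X_i^*$, so small that all matrices in its closure are invertible. Let $\mathcal V=\bigcup_i\mathcal V_i$, and let $\mathcal O$ and $\eps_*$ be as in Proposition \ref{cycle}. Fix $\eps\in(0,\eps_*)$ so small that, for all $X\in\overline{\mathcal V}$, the phase of $X/\eps$ is within $\delta$ of $-\frac\pi2\operatorname{sgn}\det X$. This is possible by Proposition \ref{cycle}(1). Put
\[
K=\{(X,S_\eps(X)):X\in\overline{\mathcal V}\}.
\]
Let $U$ be the set of states that can be joined to a point of $\mathcal O$ by finitely many steps, possibly none, with tips in $\mathcal V$.

\begin{lem}\label{open}
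The set $U$ is bounded and open. If there is a step from $z$ to $z'\in U$ with tip $X\in\mathcal V$, then the segment from $z'$ to $(X,S_\eps(X))$ lies in $U$, except possibly for its last point.
\end{lem}

\begin{proof}
The set $U$ lies in the convex hull of $\mathcal O\cup K$, so it is bounded. Each interior point of the segment is one step from $z'$, so it lies in $U$.

For openness we use induction on the number of steps. Consider a step from $z=(P,Q)$ to an interior point $z'$ of $U$, with tip $X=P+s\,a\otimes a\in\mathcal V$, ratio $\rho$, and $a\cdot(Q-S_\eps(X))a=0$. By \eqref{LH}, the function $s\mapsto a\cdot S_\eps(P+s\,a\otimes a)a$ has positive derivative. So for $\tilde z=(\tilde P,\tilde Q)$ near $z$, there is $\tilde s$ near $s$ such that $\tilde X=\tilde P+\tilde s\,a\otimes a$ satisfies $a\cdot(\tilde Q-S_\eps(\tilde X))a=0$. This gives a step from $\tilde z$ to $\rho\tilde z-(\rho-1)(\tilde X,S_\eps(\tilde X))$. The latter state is near $z'$, and hence in $U$.
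\end{proof}

A \emph{perturbation} on an open set is a pair $w=(D^2\phi,T)$, where $\phi$ and $T$ are smooth and compactly supported, $T$ is $\Sym(3)$-valued, and $\partial_{jk}T^{jk}=0$. Perturbations have mean zero, as one sees by testing $T$ with quadratic polynomials. The class of perturbations is preserved by sums and by the rescaling $w\mapsto w((\cdot-x_0)/r)$. Let $\mathcal Q$ be the open unit cube.

\begin{lem}\label{wave}
Suppose that $[z_1,z_2]\subset U$ and $z_1-z_2\in\mathcal W$. Let $z=\tau z_1+(1-\tau)z_2$, with $0<\tau<1$. There is a perturbation $w$ on $\mathcal Q$ such that $z+w$ takes values in $U$, and equals $z_1$ and $z_2$ on open sets whose measures are as close as we wish to $\tau$ and $1-\tau$.
\end{lem}

\begin{proof}
Write $z_1-z_2=(s\,a\otimes a,Z)$ with $|a|=1$ and $a\cdot Za=0$. The matrix $N=Z+a\otimes Za-Za\otimes a$ has symmetric part $Z$ and satisfies $Na=0$.

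Choose a smooth $1$-periodic function $h:\R\to[-\tau,1-\tau]$ of mean zero. We require it to equal $1-\tau$ and $-\tau$ on intervals occupying fractions of the period close to $\tau$ and $1-\tau$. Let $h_1,h_2$ be periodic functions with $h_1'=h$ and $h_2'=h_1$. Let $\zeta\in C_c^\infty(\mathcal Q;[0,1])$ equal $1$ on an open set of measure close to $1$. Put
\[
\phi=sk^{-2}\zeta\,h_2(k\,a\cdot x),\qquad\psi=k^{-1}\zeta\,h_1(k\,a\cdot x).
\]
The matrix field $(a\cdot D\psi)N-(ND\psi)\otimes a$ has divergence free rows. So its symmetric part $T$ has zero double divergence. Moreover
\[
(D^2\phi,T)=\zeta\,h(k\,a\cdot x)\,(z_1-z_2)+O(1/k),
\]
and the error vanishes on the interior of $\{\zeta=1\}$. Since $U$ is open, a large $k$ gives the result.
\end{proof}

\begin{lem}\label{laminate}
For every $z\in U$ and $\sigma>0$ there is a perturbation $w$ on $\mathcal Q$ such that $z+w$ takes values in $U$,
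\[
\int_{\mathcal Q}\dist(z+w,K)\,dx<\sigma,
\]
and the determinant of the first component of $z+w$ takes both signs.
\end{lem}

\begin{proof}
Join $z$ to $\mathcal O$ and then to $z_*$. Then go repeatedly around the six steps that join $z_*$ to itself. This gives steps $z=z_0\to z_1\to\dots\to z_l$ in $U$, for which the product of the ratios $\rho_1\cdots\rho_l$ is as large as we wish.

By Lemma \ref{open}, the state $z_{i-1}$ lies on a segment in $U$, with direction in $\mathcal W$, whose ends are $z_i$ and a state $y_i$ arbitrarily close to the point of $K$ given by the $i$-th tip. The weight of $z_i$ is arbitrarily close to $1/\rho_i$.

Apply Lemma \ref{wave} to the first segment. Fill the open set where the value is $z_1$, up to a set of small measure, with finitely many disjoint cubes. On each cube add a rescaled perturbation for the second segment. Continue in this way $l$ times. The result takes values in $U$, and each $y_i$ is attained. Outside a set of measure arbitrarily close to $(\rho_1\cdots\rho_l)^{-1}$, the value is one of the $y_i$. Since $U$ is bounded and the tips have determinants of both signs, the lemma follows.
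\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\mathcal X_0$ be the set of maps $z_*+w$ with values in $U$, where $w$ is a perturbation on $\Omega$. Let $\mathcal X$ be its weak$^*$ closure in $L^\infty(\Omega)$. This is a nonempty compact metrizable space. Each of its elements has the form $(D^2u,Q)$, where $\partial_{jk}Q^{jk}=0$ and $u-\frac12x\cdot P_*x$ extends by zero to a function in $C^{1,1}(\R^3)$.

\emph{Claim.} Let $z\in\mathcal X_0$, $\sigma>0$, and let $B\subset\Omega$ be a ball. There are $z_k\in\mathcal X_0$ converging weakly$^*$ to $z$ such that, for large $k$, we have $\int_\Omega\dist(z_k,K)\le3\sigma|\Omega|$ and the determinant of the first component of $z_k$ takes both signs in $B$.

The range of $z$ is a compact subset of $U$. For each $\xi$ in this range, let $w_\xi$ be given by Lemma \ref{laminate}. Its conclusions persist, with $2\sigma$ in place of $\sigma$, if the constant $\xi$ is replaced by any function with values in a small ball around $\xi$. Finitely many of these balls cover the range. Take the cubes of a grid of side $1/k$ that are contained in $\Omega$. For large $k$, the map $z$ sends each cube into one of the balls. On that cube we add to $z$ the corresponding rescaled $w_\xi$. The added terms are uniformly bounded and have mean zero on each cube, and the cubes exhaust $\Omega$ in measure. This proves the claim.

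The inclusion $\mathcal X\to L^2(\Omega)$ is a pointwise limit of continuous maps, namely mollifications. By Baire's theorem, its points of continuity form a residual set. Let $z$ be such a point. By the claim and a diagonal argument, there are $z_k\to z$ in $\mathcal X$ with $\int\dist(z_k,K)\to0$. The convergence is then strong in $L^2$, so $z\in K$ a.e. Thus $D^2u\in\overline{\mathcal V}$ and $Q=S_\eps(D^2u)$ a.e., and $u/\eps$ solves \eqref{V}.

For a ball $B\subset\Omega$, let $\mathcal G_B\subset\mathcal X$ consist of the elements for which $\det D^2u$ takes each sign on a subset of $B$ of positive measure. The map $z\mapsto\det D^2u$ is weak$^*$ continuous on $\mathcal X$, and the conditions ``$\ge0$ a.e. in $B$'' and ``$\le0$ a.e. in $B$'' are weak$^*$ closed. So $\mathcal G_B$ is open. It is dense by the claim. Hence some point of continuity lies in $\mathcal G_B$ for all balls $B\subset\Omega$ with rational center and radius. By the choice of $\eps$, the corresponding function $u/\eps$ has all the required properties.
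\end{proof}

\section{Excess decay and the proof of Theorem \ref{T4}}\label{sexcess}

From now on $n\ge2$ and $\|D^2u\|\le\Lambda$. Constants depend only on $n$ and $\Lambda$, and all balls lie in $\Omega$. Define the excess
\[
\Ex(x,r)=\fint_{B_r(x)}\big|D^2u-(D^2u)_{B_r(x)}\big|^2 .
\]
For $P\in\Sym(n)$ with $\|P\|\le\Lambda$, write $G=(I+P^2)^{-1}$. By \eqref{LH} and Plancherel's theorem,
\begin{equation}\label{garding}
\int D^2F(P)[D^2\phi,D^2\phi]=F(P)\int(G:D^2\phi)^2\ge c\int|D^2\phi|^2
\end{equation}
for all $\phi\in W^{2,2}_0$.

The first three lemmas adapt standard arguments; compare \cite{CW,BCW}, and \cite{BS} for uniformly convex integrands. The theorems of Campanato, John--Nirenberg and Gehring can be found in \cite{GM}.

\begin{lem}\label{smooth}
A $C^{2,\alpha}$ solution of \eqref{V} is real analytic.
\end{lem}

\begin{proof}
A difference quotient $v$ of $u$, with increment $he$, satisfies
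\[
\int a_h[D^2v,D^2\eta]=0,\qquad a_h(x)=\int_0^1D^2F\big(sD^2u(x+he)+(1-s)D^2u(x)\big)\,ds .
\]
On a small ball around $x_0$, and for small $h$, the form $a_h$ is uniformly close to $D^2F(D^2u(x_0))$. So it is coercive on $W_0^{2,2}$ of that ball, by \eqref{garding}. Taking $\eta=\zeta^4v$ for a cutoff $\zeta$ gives $\|D^2(\zeta^2v)\|_{L^2}\le C(\zeta)\|v\|_{W^{1,2}}$, uniformly in $h$. Hence $u\in W^{3,2}_{loc}$, and \eqref{G} holds by Proposition \ref{equiv}.

The coefficients of \eqref{G} are $C^\alpha$, so $\theta\in C^{1,\alpha}$. Schauder estimates for the elliptic equation $\sum\arctan\lambda_j=\theta$ then give $u\in C^{3,\alpha}$. Iterating, $u$ is smooth. A smooth solution of an analytic elliptic equation is analytic \cite[Chapter 6]{Mor}.
\end{proof}

\begin{lem}\label{compare}
If $u$ solves \eqref{V}, $\|P\|\le\Lambda$ and $0<\rho\le1$, then
\[
\Ex(x,\rho r)\le C\rho^2\fint_{B_r(x)}|D^2u-P|^2+C\rho^{-n}\fint_{B_r(x)}|D^2u-P|^4 .
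\]
\end{lem}

\begin{proof}
Let $N=D^2u-P$ and $\mathcal R=S(D^2u)-S(P)-DS(P)[N]$, so that $|\mathcal R|\le C|N|^2$. By \eqref{garding}, there is $\phi\in W_0^{2,2}(B_r(x))$ such that
\[
\int D^2F(P)[D^2\phi,D^2\eta]=-\int\mathcal R:D^2\eta\qquad\text{for all }\eta\in W_0^{2,2}(B_r(x)),
\]
and $\int|D^2\phi|^2\le C\int|N|^4$. By \eqref{V}, the function $h(y)=u(y)-\frac12y\cdot Py-\phi(y)$ satisfies $(G^{jk}\partial_{jk})^2h=0$. Interior estimates bound the mean square oscillation of $D^2h$ on $B_{\rho r}(x)$ by $C\rho^2\fint_{B_r(x)}|D^2h|^2$. Since $N=D^2h+D^2\phi$ is bounded, the lemma follows.
\end{proof}

\begin{lem}\label{smallbmo}
There is $\eps_0>0$ with the following property. If $u$ solves \eqref{V} in a ball $B$, and $\Ex(y,s)\le\eps_0$ for all $B_s(y)\subset B$, then $u$ is analytic in $B$.
\end{lem}

\begin{proof}
For $B_r(x)\subset B$, let $m(x,r)=\sup\{\Ex(y,s):B_s(y)\subset B_r(x)\}$. If $0<\rho<1$ and $B_s(y)\subset B_{\rho r/4}(x)$, then $B_{2s/\rho}(y)\subset B_r(x)$. Apply Lemma \ref{compare} on $B_{s/\rho}(y)$, with $P$ the mean of $D^2u$ there, and use the John--Nirenberg inequality. This gives
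\[
m(x,\rho r/4)\le C\rho^2m(x,r)+C\rho^{-n}m(x,r)^2 .
\]
Choose $\rho$ and then $\eps_0$ so that the right side is at most $m(x,r)/2$. By iteration and Campanato's theorem, $D^2u$ is locally H\"older continuous. Now apply Lemma \ref{smooth}.
\end{proof}

The next estimate uses Hamiltonians that depend on $y$, which are not available for solutions of \eqref{V}.

\begin{prop}\label{cacc}
If $\Gamma_u$ is Hamiltonian stationary, $\|P\|\le\Lambda$ and $q\in\R^n$, then
\[
\int_{B_{r/2}(x_0)}|D^2u-P|^2\le\frac C{r^2}\int_{B_r(x_0)}|Du-Px-q|^2 .
\]
\end{prop}

\begin{proof}
Let $p$ be the quadratic polynomial with Hessian $P$ for which $v=u-p$ and $Dv$ have mean zero on $B_r(x_0)$. This corresponds to the value of $q$ that minimizes the right side. Put $N=D^2v$. Let $\chi=\zeta^4$, where $\zeta$ is a standard cutoff supported in $B_r(x_0)$ and equal to $1$ on $B_{r/2}(x_0)$. Consider the Hamiltonian
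\[
f(x,y)=\chi(x)\Big(v(x)+\tfrac12\,(y-Dp(x))\cdot PG\,(y-Dp(x))\Big).
\]
It is admissible in \eqref{fv}. Indeed, if the term $v(x)$ is mollified, the corresponding integrands converge in $L^1$.

Put $f_0=v+\frac12Dv\cdot PG\,Dv$. Since $I-P^2G=G$, along the graph we have
\[
f_y=\chi\,PG\,Dv,\qquad f_x=\chi\,G\,Dv+f_0D\chi .
\]
Insert these in \eqref{fv}. Using $SG-APG=ANG$ and $\int S(P):D(f_0D\chi)=0$, we obtain
\[
0=\int\chi\tr(ANGN)+D\chi\cdot ANG\,Dv+\big(S(D^2u)-S(P)\big):D(f_0D\chi).
\]
The matrices $A$ and $G$ are uniformly positive definite, so $\tr(ANGN)\ge c|N|^2$. Also $|S(D^2u)-S(P)|\le C|N|$. On $B_r(x_0)$ we have $|Dv|\le Cr$, so that $|f_0|\le|v|+Cr|Dv|$, and we have $|Df_0|\le C|Dv|$. Therefore
\[
\int\zeta^4|N|^2\le C\int\zeta^2|N|\Big(\frac{|Dv|}r+\frac{|v|}{r^2}\Big).
\]
The Cauchy--Schwarz and Poincar\'e inequalities finish the proof.
\end{proof}

\begin{cor}\label{decay}
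There are $\rho\in(0,\frac12)$ and $\eps_1\in(0,\rho^n\eps_0]$ such that, if $\Gamma_u$ is Hamiltonian stationary and $\Ex(x,r)\le\eps_1$, then $\Ex(x,\rho r)\le\frac12\Ex(x,r)$.
\end{cor}

\begin{proof}
Let $P$ be the mean of $D^2u$ on $B_r(x)$. Proposition \ref{cacc} and the Sobolev--Poincar\'e inequality give a weak reverse H\"older inequality for $|D^2u-P|$, with exponents $2$ and $2n/(n+2)$, on all balls. By Gehring's lemma there is $p\in(2,4]$, depending only on $n$ and $\Lambda$, such that
\[
\fint_{B_{r/2}(x)}|D^2u-P|^4\le C\fint_{B_{r/2}(x)}|D^2u-P|^p\le C\,\Ex(x,r)^{p/2}.
\]
Lemma \ref{compare}, applied on $B_{r/2}(x)$, now gives
\[
\Ex(x,\rho r)\le C\rho^2\Ex(x,r)+C\rho^{-n}\Ex(x,r)^{p/2}.
\]
Choose $\rho$ small, and then $\eps_1$.
\end{proof}

We fix these values of $\rho$ and $\eps_1$.

\begin{lem}\label{criterion}
Let $u$ solve \eqref{V}, and suppose that for all balls in $\Omega$
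\begin{equation}\label{star}
\Ex(x,r)\le\eps_1\quad\Longrightarrow\quad\Ex(x,\rho r)\le\eps_1 .
\end{equation}
If $\Ex(x_0,R)\le2^{-n}\eps_1$, then $u$ is analytic in $B_{R/2}(x_0)$.
\end{lem}

\begin{proof}
For $x\in B_{R/2}(x_0)$ we have $\Ex(x,R/2)\le2^n\Ex(x_0,R)\le\eps_1$. Iterating \eqref{star} gives $\Ex(x,s)\le\rho^{-n}\eps_1\le\eps_0$ for all $s\le R/2$. Apply Lemma \ref{smallbmo}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
We first observe that for each $\sigma>0$ there is $\kappa=\kappa(n,\Lambda,\sigma)>0$ with the following property. For any function $u$ on $B_1$ with $\|D^2u\|\le\Lambda$, there is a ball $B_r(y)\subset B_1$ with $r\ge\kappa$ on which $|Du-Px-q|<\sigma r$, for some $q\in\R^n$ and some $P\in\Sym(n)$ with $\|P\|\le\Lambda$. Otherwise, take a sequence of counterexamples with $\kappa\to0$. After subtracting affine functions, a subsequence converges in $C^1$. The limit is twice differentiable at some point, so it has the required property on some ball. Nearby terms of the sequence then have it on the same ball, which is a contradiction.

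Now let $\Gamma_u$ be Hamiltonian stationary. By Proposition \ref{cacc}, $\Ex(y,r/2)\le C\sigma^2$ on the ball just found. Fix $\sigma$ with $C\sigma^2\le2^{-n}\eps_1$. By Corollary \ref{decay} and Lemma \ref{criterion}, $u$ is analytic in $B_{r/4}(y)$.

By scaling, every ball of radius $R$ in $\Omega$ contains a ball of radius $\kappa R/4$ that misses $\Sing u$. So there is an integer $k=k(n,\Lambda)\geq2$ such that, whenever a cube in $\Omega$ is divided into $k^n$ equal cubes, one of them misses $\Sing u$. Iterating this subdivision,
\[
\dim_{\mathcal H}\Sing u\le\frac{\log(k^n-1)}{\log k}<n .
\]
Outside $\Sing u$, the function $u$ is analytic by Lemma \ref{smooth}.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{sphase}

We begin with a compactness property that comes from the calibration of Harvey and Lawson \cite{HL}.

\begin{lem}\label{compact}
Let $u_k$ be functions on a ball $B$ with $\|D^2u_k\|\le\Lambda$. Suppose that their phases satisfy $\fint_B|\theta_k-(\theta_k)_B|\to0$. After subtracting affine functions, a subsequence converges strongly in $W^{2,2}(B)$ to a function of constant phase.
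\end{lem}

\begin{proof}
We may assume that $u_k\to u$ weakly$^*$ in $W^{2,\infty}$, and that $\theta_k\to c$ in $L^1$ for a constant $c$. Let $\mathbf m(M)$ be the vector of all minors of $M$ of positive order. Then $\mathbf m(D^2u_k)\to\mathbf m(D^2u)$ weakly$^*$. Since $\det(I+\ii M)$ is affine in $\mathbf m(M)$,
\[
F(D^2u_k)\,e^{\ii(\theta_k-c)}\longrightarrow e^{-\ii c}\det(I+\ii D^2u)\qquad\text{weakly}^* .
\]
So the right side is also the weak$^*$ limit of $F(D^2u_k)$. It is therefore real and positive, and hence equal to its modulus $F(D^2u)$. In particular $\int_BF(D^2u_k)\to\int_BF(D^2u)$.

By the Cauchy--Binet formula, $F=\sqrt{1+|\mathbf m|^2}$. This is uniformly convex in $\mathbf m$ on bounded sets. It follows that $\mathbf m(D^2u_k)\to\mathbf m(D^2u)$ in $L^2$. Thus $D^2u_k\to D^2u$ in $L^2$, and the phase of $u$ is $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
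\emph{Step 1. If $\omega$ is small, then \eqref{star} holds.} Otherwise, after rescaling, there are $u_k$ on $B_1$ that satisfy \eqref{bmo} with $\omega_k\to0$, and whose excesses satisfy $\Ex_k(0,1)\le\eps_1<\Ex_k(0,\rho)$. The limit given by Lemma \ref{compact} has $\Ex(0,1)\le\eps_1\le\Ex(0,\rho)$. Its phase is constant, so its graph is Hamiltonian stationary by Proposition \ref{equiv}. This contradicts Corollary \ref{decay}.

\emph{Step 2. Covering the singular set.} We claim that the following holds for small $\omega$, whenever $u$ satisfies the hypotheses of the theorem on $B_2$. If $n\le4$, then $\Sing u\cap\overline B_1$ is empty. If $n\ge5$, it is covered by finitely many balls $B_{r_i}(x_i)$ with
\begin{equation}\label{cover}
x_i\in\overline B_1,\qquad r_i\le\tfrac12,\qquad\sum_ir_i^{\,n-3}\le\tfrac12 .
\end{equation}

Suppose that $u_k$ are counterexamples with $\omega_k\to0$, and let $u_\infty$ be the limit given by Lemma \ref{compact}. By Theorem \ref{BOS}, the compact set $\Sing u_\infty\cap\overline B_1$ is empty if $n\le4$. If $n\ge5$, it has $\mathcal H^{n-3}$ measure zero, so it has a finite cover satisfying \eqref{cover}.

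The part of $\overline B_1$ left uncovered is compact and consists of regular points of $u_\infty$. So it is covered by finitely many balls $B_{s/2}(y)$ such that $B_s(y)\subset B_2$ and the excess of $u_\infty$ on $B_s(y)$ is less than $2^{-n}\eps_1$. By strong convergence, the same excess bounds hold for $u_k$ when $k$ is large. By Step 1 and Lemma \ref{criterion}, $u_k$ is analytic on these balls $B_{s/2}(y)$. This contradicts the choice of $u_k$.

\emph{Step 3. Conclusion.} The hypotheses are scale invariant, and $B_{2r_i}(x_i)\subset B_2$. For $n\ge5$ we can therefore apply Step 2 again on each $B_{2r_i}(x_i)$, and so on. After $j$ iterations we have a cover of $\Sing u\cap\overline B_1$ with $\sum r_i^{n-3}\le2^{-j}$. Applying this around each point of $\Omega$, we get $\mathcal H^{n-3}(\Sing u)=0$. For $n\le4$, Step 2 shows directly that $\Sing u$ is empty.

In either case, the compact subsets of $\Sing u$ have capacity zero. Outside $\Sing u$, the function $u$ is smooth and solves \eqref{G}, by Proposition \ref{equiv}. By Lemma \ref{remove}, it is a weak solution of \eqref{G} on $\Omega$. The last assertion of the theorem follows from Theorem \ref{BOS} and Lemma \ref{smooth}.
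\end{proof}

\end{document}
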